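\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}
\def\l{\lambda}
\def\e{\epsilon}
\def\tA{\tilde{A}}
\def\tT{\tilde{T}}
\def\bA{\bar{A}}
\def\bK{\bar{K}}
\def\Alt{\mathrm{Alt}}
\def\Ext{\mathrm{Ext}}
\def\Tor{\mathrm{Tor}}
\def\Gr{\mathrm{Gr}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}
\title{An elliptic quantization of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A line bundle of degree $n$ on an elliptic curve defines a Feigin--Odesskii Poisson structure on the Grassmannian $\Gr(k,n)$. We quantize this structure by a quadratic algebra $A_{k,n}(\eta)$ whose relations are theta-function analogues of the Pl\"ucker relations. For every $\eta\in\C$, points of finite order included, we prove that $A_{k,n}(\eta)$ is a Koszul, noetherian, Artin--Schelter Gorenstein domain with the Hilbert series of the Pl\"ucker algebra. This extends to all Grassmannians results of Tate and Van den Bergh on Sklyanin algebras, which are the case $k=1$. For $2\le k\le n-2$, the closest earlier statement known to us is the flatness of a related algebra for generic $\eta$, asserted by Odesskii and Feigin in 1998.
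\end{abstract}

\section{Elliptic Pl\"ucker algebras}

We begin by defining the algebras and collecting the classical facts that will be needed.

\paragraph{Notations:} throughout, $1\le k\le n-1$ and $m=k(n-k)$. We fix $\tau$ with $\mathrm{Im}(\tau)>0$ and put $E=\C/(\Z+\tau\Z)$. The parameter $\eta\in\C$ is arbitrary, and $\delta=(k+1)\eta/n$. The set of $k$-element subsets of $\{1,\ldots,n\}$ is $\PP$. For any subset $I$, its indicator vector is $\e_I\in\Z^n$, and $\l_I=(\l_i)_{i\in I}$ for $\l\in\C^n$. We write $\mathbf{1}=(1,\ldots,1)$.

\paragraph{Theta functions:} let $\theta$ be the odd Jacobi theta function, so that $\theta(x+1)=-\theta(x)$ and $\theta(x+\tau)=-e^{-i\pi\tau-2i\pi x}\theta(x)$. For $c\in\C$, let $\Theta(c)$ be the space of entire functions with
$$f(x+1)=(-1)^nf(x),\qquad f(x+\tau)=(-1)^ne^{-i\pi n\tau-2i\pi(nx-c)}f(x).$$
It has dimension $n$, and $f(x)\mapsto f(x-t)$ identifies it with $\Theta(c+nt)$. We put $V=\Theta(0)=H^0(E,\mathcal{L})$, where $\mathcal{L}$ has degree $n$.

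We regard $\Lambda^q(c)=\Lambda^q\Theta(c)$ as a space of skew-symmetric functions of $q$ variables, the wedge product being the signed sum over shuffles. A nonzero element of $\Theta(c)$ has $n$ zeros on $E$, with sum $c$. This gives the \emph{interpolation property}: for generic $\l\in\C^n$, the functionals $f\mapsto f(\l_I)$, $|I|=q$, form a basis of $\Lambda^q(c)^*$.

\subsection{The classical Pl\"ucker algebra}

Let $\Gr(k,n)$ be the variety of $k$-planes in $V^*$, and let $\mathcal{A}=\bigoplus_dH^0(\Gr(k,n),\OO(d))$. This algebra is generated by $\mathcal{A}_1=\Lambda^kV$.

Choose any total order $\prec$ on $\{1,\ldots,n\}$. For $I=\{i_1\prec\cdots\prec i_k\}$ and $J=\{j_1\prec\cdots\prec j_k\}$, write $I\preceq J$ if $i_t\preceq j_t$ for all $t$. This makes $\PP$ a distributive lattice whose maximal chains have $m+1$ elements. A word $p_{I_1}\cdots p_{I_d}$ in letters $p_I$, $I\in\PP$, is \emph{standard} if $I_1\preceq\cdots\preceq I_d$. Its \emph{weight} is $\sum_j\e_{I_j}$. The \emph{height} of $I$ is the sum of the positions of its elements in the order $\prec$. We order the letters totally by height, breaking ties arbitrarily, and we compare words of equal length lexicographically.

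Let $h_d$ be the number of standard words of length $d$, and $h(t)=\sum h_dt^d$. We shall use three classical facts (see \cite{Fu}, \cite{Ho}):
\begin{enumerate}
\item $\mathcal{A}_d$ is an irreducible $\mathfrak{gl}(V)$-module;
\item the standard words in the Pl\"ucker coordinates form a basis of $\mathcal{A}$;
\item $h$ has a pole of order $m+1$ at $t=1$, and $h(t^{-1})=(-1)^{m+1}t^nh(t)$.
\end{enumerate}

\subsection{The algebra $A_{k,n}(\eta)$}

Put $\gamma(x)=\theta(x+\eta)/\theta(x)$. For two lists of variables put $\gamma(X,Y)=\prod_{x\in X,\,y\in Y}\gamma(x-y)$. Since $\gamma(x+1)=\gamma(x)$ and $\gamma(x+\tau)=e^{-2i\pi\eta}\gamma(x)$, we have a linear map
$$\Delta_{s,t}:\Lambda^{s+t}(c)\to\Lambda^s(c-t\eta)\otimes\Lambda^t(c+s\eta),\qquad f(X,Y)\mapsto f(X,Y)\gamma(X,Y).$$
The poles of $\gamma(X,Y)$ are cancelled by the skew-symmetry of $f$.

\paragraph{Elliptic Pl\"ucker relations:} let $a,b\ge0$ with $a+b=k-1$, and put $c'=c+(k+1)\eta$. Define
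$$\rho_a:\Lambda^a(c)\otimes\Lambda^{k+1}(c+(a+1)\eta)\otimes\Lambda^b(c')\to\Lambda^k(c)\otimes\Lambda^k(c')$$
by $\rho_a=(\wedge\otimes\wedge)(1\otimes\Delta_{k-a,k-b}\otimes1)$. Explicitly,
\begin{equation}\label{E:rel}
\rho_a(G)(X,Y)=\sum\pm\,G(X';X'',Y';Y'')\,\gamma(X'',Y').
\end{equation}
The sum is over splittings $X=X'\sqcup X''$ and $Y=Y'\sqcup Y''$ with $|X'|=a$ and $|Y''|=b$, and the signs are those of the two shuffles.

Let $T$ be the tensor algebra of $\Lambda^kV$. We identify $T_d$ with $\bigotimes_{j=0}^{d-1}\Lambda^k(j(k+1)\eta)$ by sending $f_0\otimes\cdots\otimes f_{d-1}$ to $\prod_jf_j(X_j-j\delta)$.

\paragraph{Definition:} let $R\subset T_2$ be the sum of the images of $\rho_0,\ldots,\rho_{k-1}$ for $c=0$. The \emph{elliptic Pl\"ucker algebra} is $A=A_{k,n}(\eta)=T/(R)$.

\paragraph{}The maps $\rho_a$ commute with simultaneous translation of all variables. Hence the degree $d$ part of $(R)$ is the sum of the images of the $\rho_a$ placed in two adjacent factors.

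\begin{lem}\label{L:op}
The algebra $A$ has a graded anti-automorphism.
\end{lem}
\textbf{Proof:} extend $f(X)\mapsto f(-X)$ to an anti-automorphism of $T$. On $T_2$ it sends $F(X,Y)$ to $F(\delta-Y,\delta-X)$. This substitution preserves $\gamma(x-y)$, and $f(x)\mapsto f(\delta-x)$ takes $\Theta(c)$ to $\Theta((k+1)\eta-c)$. So it exchanges the images of $\rho_a$ and $\rho_b$. $\square$

\paragraph{Remark:} for $k=1$, $A$ is the Sklyanin algebra on $n$ generators. Tate and Van den Bergh \cite{TV} proved that it is a Koszul, Artin--Schelter regular noetherian domain with the Hilbert series of a polynomial ring. The algebras $Q_{n,k}$ of \cite{O}, \cite{CKS} generalize it in a different direction, since they still quantize projective spaces.

For Grassmannians, Odesskii and Feigin \cite[\S4.3]{OF} wrote down a subalgebra of an elliptic shuffle algebra and stated that it is a flat deformation for generic values of the parameter. We know of no results on its special values or on its ring theory. We do not use their construction, and we do not prove that it agrees with ours. Hua and Polishchuk \cite{HP} studied the Feigin--Odesskii Poisson structure on $\Gr(k,n)$, and showed that for a cycle of $n$ rational curves it becomes a twist of the standard one. The standard structure is quantized by the quantum Grassmannian, whose Gorenstein property is due to Lenagan and Rigal \cite{LR}.

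\section{The homomorphism $\iota:A\to\tA$}

The algebra $A$ has no evident weight grading. Here we embed it in a ring that has one, and obtain a straightening law there.

\subsection{Coefficients depending on $\l$}

Let $K=\C(E^n)$ be the field of meromorphic functions of $\l\in\C^n$ that are elliptic in each variable. For $I\in\PP$, define an automorphism of $K$ by
$$(\sigma_I\varphi)(\l)=\varphi(\l+\eta\e_I-\delta\mathbf{1}).$$
Let $\tT$ be the ring generated by $K$ and letters $p_I$, subject only to $p_I\varphi=\sigma_I(\varphi)p_I$. The words form a basis of $\tT$ over $K$ on either side, and $\tT$ is graded both by length and by weight.

Fix a nonzero $w\in\Lambda^kV$ and put $w_I=w(\l_I)$. Define a homomorphism $\iota:T\to\tT$ by
$$\iota(f)=\sum_{I\in\PP}\frac{f(\l_I)}{w_I}\,p_I,\qquad f\in\Lambda^kV.$$
For $F\in T_2$ this gives
\begin{equation}\label{E:iota}
\iota(F)=\sum_{I,J}\frac{F(\l_I,(\l+\eta\e_I)_J)}{w_I\,\sigma_I(w_J)}\,p_Ip_J.
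\end{equation}

\begin{lem}\label{L:free}
Multiplication induces bijections $K\otimes_\C T_d\to\tT_d$ and $T_d\otimes_\C K\to\tT_d$.
\end{lem}
\textbf{Proof:} the dimensions agree, so surjectivity suffices. The interpolation property gives $\tT_1=K\iota(T_1)$. Moving the coefficient of $p_I$ to the right replaces $\l_I$ by $(\l+(\delta-\eta)\mathbf{1})_I$, so it also gives $\tT_1=\iota(T_1)K$. Therefore $\tT_d=\tT_{d-1}\iota(T_1)=\iota(T_1)\tT_{d-1}$, and we conclude by induction. $\square$

\begin{lem}\label{L:garnir}
The space $K\iota(R)$ is spanned by elements $r_{C,U,D}$, indexed by the triples of subsets with $|U|=k+1$ and $|C|+|D|=k-1$. They have the form
$$r_{C,U,D}=\sum_S\varphi_S\;p_{C\cup S}\,p_{S'\cup D},\qquad\varphi_S\in K^\times,$$
where the sum is over all splittings $U=S\sqcup S'$ with $|S|=k-|C|$ and $C\cap S=S'\cap D=\emptyset$. Up to a nonzero meromorphic factor independent of $S$,
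\begin{equation}\label{E:coef}
\varphi_S=\pm\frac{\gamma(\mu_S,\mu_{S'})}{w_{C\cup S}\,\sigma_{C\cup S}(w_{S'\cup D})},\qquad\mu=\l+\eta\e_C.
\end{equation}
\end{lem}
\textbf{Proof:} substitute (\ref{E:rel}) into (\ref{E:iota}). The terms in the coefficient of $p_Ip_J$ correspond to splittings $I=C\sqcup S$ and $J=S'\sqcup D$.

Suppose that $i\in S\cap S'$. Then $X''$ contains $\l_i$ and $Y'$ contains $\l_i+\eta$, and the term vanishes. Indeed, if $\eta\notin\Z+\tau\Z$ it contains the factor $\gamma(-\eta)=0$. Otherwise $\gamma$ is entire and $G$ vanishes by skew-symmetry.

Suppose now that $S\cap S'=\emptyset$. Put $U=S\cup S'$, $\mu=\l+\eta\e_C$ and $\nu=\mu+\eta\e_U$. Then
$$X'=\l_C,\qquad X''=\mu_S,\qquad Y'=\mu_{S'},\qquad Y''=\nu_D.$$
Up to sign, the value of $G$ is thus $\mathrm{ev}_{C,U,D}(G)=G(\l_C;\mu_U;\nu_D)$, which does not depend on $S$. Hence
$$\iota(\rho_a(G))=\sum_{|C|=a}\mathrm{ev}_{C,U,D}(G)\,r^0_{C,U,D},$$
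where $r^0_{C,U,D}$ has the coefficients (\ref{E:coef}).

Apply the interpolation property successively to the three groups of variables. It shows that for generic $\l$ the functionals $\mathrm{ev}_{C,U,D}$ with $|C|=a$ form a basis of the dual of the source of $\rho_a$. For each triple choose $G_0$ with $\mathrm{ev}_{C,U,D}(G_0)\ne0$, and set $r_{C,U,D}=\mathrm{ev}_{C,U,D}(G_0)\,r^0_{C,U,D}$. Its coefficients are elliptic, because each summand of (\ref{E:rel}) has the multipliers of an element of $T_2$. As $G$ runs over a basis, the ratios $\mathrm{ev}_{C,U,D}(G)/\mathrm{ev}_{C,U,D}(G_0)$ form an invertible matrix over $K$. The lemma follows. $\square$

\paragraph{}Each $r_{C,U,D}$ is homogeneous of weight $\e_C+\e_U+\e_D$. So $K\iota(R)$ is also stable under right multiplication by $K$. By Lemma \ref{L:free}, $\tT_i\,\iota(R)\,\tT_j=K\iota(T_iRT_j)$. Let $\tA$ be the quotient of $\tT$ by the ideal generated by all the $r_{C,U,D}$. We have proved:

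\begin{cor}\label{C:free}
The map $\iota$ induces an embedding $A\to\tA$, and multiplication gives bijections $K\otimes_\C A\to\tA$ and $A\otimes_\C K\to\tA$.
\end{cor}

\paragraph{Remark:} for $k=1$, $\iota$ is the map from a Sklyanin algebra to an exchange algebra \cite{O}. It is a form of the vertex-IRF transform. The use of this transform with shifts of $\l$ to identify whole tensor products, as in Lemma \ref{L:free}, appears in \cite{ES}.

\subsection{Straightening}

\begin{prop}\label{P:str}
For any order $\prec$, a nonstandard word is equal in $\tA$ to a $K$-linear combination of smaller standard words. Moreover $1\le\dim A_d\le h_d$.
\end{prop}
\textbf{Proof:} let $I\not\preceq J$, say $j_t\prec i_t$. Take
$$C=\{i_1,\ldots,i_{t-1}\},\quad U=\{j_1,\ldots,j_t,i_t,\ldots,i_k\},\quad D=\{j_{t+1},\ldots,j_k\}.$$
The word $p_Ip_J$ occurs in $r_{C,U,D}$, for the subset $S$ made of the $k-t+1$ largest elements of $U$. For every other $S$, the set $C\cup S$ has smaller height than $I$. So $p_Ip_J$ is a combination of smaller words, and the first assertion follows by induction. Together with Corollary \ref{C:free}, it gives $\dim A_d=\dim_K\tA_d\le h_d$.

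The weight of a relation has at least $k+1$ nonzero coordinates. Hence $p_I^d\ne0$ in $\tA$, and $A_d\ne0$. $\square$

\paragraph{}For $\eta=0$ we have $\gamma=1$. The elements (\ref{E:rel}) then vanish in $\mathcal{A}$, because a skew-symmetric function of $k+1$ vectors of a $k$-plane is zero. So $A_{k,n}(0)$ maps onto $\mathcal{A}$, and Proposition \ref{P:str} shows that $A_{k,n}(0)=\mathcal{A}$.

\section{Flatness of the family $A_{k,n}(\eta)$}

Our next goal is to show that the upper bound is always attained.

\begin{prop}\label{P:flat}
For every $\eta\in\C$ we have $\dim A_d=h_d$. Hence, for any order $\prec$, the standard words form a basis of $\tA$.
\end{prop}

\subsection{The R-operator}

On meromorphic functions of two variables, define
$$\check R(u)F(x,y)=\theta(u)\gamma(x-y)F(y,x)+\theta(\eta)\frac{\theta(x-y-u)}{\theta(x-y)}F(x,y).$$
Let $\check R_j(u)$ be this operator acting on the variables $x_j,x_{j+1}$. Shibukawa and Ueno \cite{SU} proved the Yang--Baxter equation, which in this normalization reads
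\begin{equation}\label{E:YB}
\check R_1(u)\check R_2(u+v)\check R_1(v)=\check R_2(v)\check R_1(u+v)\check R_2(u).
\end{equation}

If $F\in\Theta(c)\otimes\Theta(c')$ and $u=c'-c-\eta$, the two terms of $\check R(u)F$ have the same multipliers, and their poles on $x=y$ cancel. We get a map
$$\check R=\check R(c'-c-\eta):\Theta(c)\otimes\Theta(c')\to\Theta(c'-\eta)\otimes\Theta(c+\eta),$$
which is Belavin's R-matrix in the form given in \cite{FP}. On $W=\Theta(c_1)\otimes\cdots\otimes\Theta(c_N)$ put $u_j=c_j-j\eta$. Then $\check R_j$ has argument $u_{j+1}-u_j$, and it exchanges $u_j$ and $u_{j+1}$. By (\ref{E:YB}), the maps $\check R_j$ satisfy the braid relations.

Let $W^-$ be the space obtained from $W$ by lowering every $c_j$ by $\eta$. Moving an extra factor from the far left to the far right with $N$ maps $\check R$ defines
$$L:\Theta(v)\otimes W\to W^-\otimes\Theta(v+N\eta).$$
By the braid relations, $L$ commutes with the maps $\check R_j$ acting on $W$ and $W^-$.

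\begin{lem}\label{L:L}
Let $\eta\ne0$ be small. Then $L$ descends, along the alternation maps $\Alt:\Theta(c)^{\otimes q}\to\Lambda^q(c)$ with $q\le k+1$, to tensor products of the spaces $\Lambda^q(c)$. It commutes there with every $\rho_a$.
\end{lem}
\textbf{Proof:} consider the product of the $\check R_j$ along a reduced word of the longest permutation $w_0\in S_q$, starting from $\Theta(c)^{\otimes q}$. Regard it as a combination $\Pi$ of permutations with meromorphic coefficients. By (\ref{E:YB}), for each $j$ we may take the rightmost factor of $\Pi$ to be
$$\check R_j(-\eta)=\theta(\eta)\gamma(x_j-x_{j+1})(1-s_j).$$
So $\Pi s_j=-\Pi$ for all $j$, and $\Pi$ is a function times $\Alt$. The coefficient of $w_0$ in $\Pi$ is $\prod_{i<j}\theta((i-j)\eta)\gamma(x_i-x_j)$. Thus $\Pi$ equals $e_q\circ\Alt$ up to a nonzero constant independent of $c$, where $e_q$ is multiplication by $\prod_{i<j}\gamma(x_i-x_j)$.

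The map $e_q$ is injective and $L$ commutes with $\Pi$. Therefore $L$ descends along $\Alt$, and commutes with $e_q$. We have
$$\wedge\circ(\Alt\otimes\Alt)=\Alt,\qquad(e_s\otimes e_t)\circ\Delta_{s,t}=e_{s+t}.$$
Since $\Alt$ is surjective and $e_s\otimes e_t$ is injective, $L$ commutes with $\wedge$ and with $\Delta_{s,t}$. Hence it commutes with $\rho_a$. $\square$

\paragraph{}The description of $\Pi$ is the one-column case of Cherednik's fusion procedure \cite{Ch}. The maps $\rho_a$ are elliptic counterparts of the Garnir relations for Specht modules, in the form given in \cite{KMR}.

\subsection{Proof of Proposition \ref{P:flat}}

Identify each $\Theta(c)$ with $V$ by translation by $c/n$. Then $A_d$ is the cokernel of a matrix depending holomorphically on $\eta$. So $\dim A_d$ takes its minimal value outside a discrete subset of $\C$. By Proposition \ref{P:str}, it suffices to show that this minimal value is $h_d$.

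Put $N=kd$, and let $J_\eta\subset V^{\otimes N}$ be the kernel of $V^{\otimes N}\to T_d\to A_d$, the first map being $\Alt^{\otimes d}$. Choose a sequence of nonzero $\eta\to0$, avoiding the discrete set, along which the subspaces $J_\eta$ converge to some $J$. By continuity $J\supset J_0$, and $J\ne V^{\otimes N}$ because $A_d\ne0$.

By Lemma \ref{L:L}, $L(V\otimes J_\eta)\subset J_\eta\otimes V$. Take $v=z\eta$ with $z$ fixed. The $j$-th factor of $L$ is then $\check R(\xi_j\eta)$, where $\xi_j=b_j-z$ and the integers $b_j$ do not depend on $z$ or $\eta$. As $\eta\to0$, the operator $\check R(\xi\eta)/\theta(\eta)$ tends to $\xi P+1$, where $P$ is the flip. Pass to the limit, and move the extra factor back to position $0$. We find that $V\otimes J$ is stable under
$$(\xi_N+P_{0N})\cdots(\xi_1+P_{01})$$
for all $z$. Taking the coefficient of $z^{N-1}$, we see that it is stable under $\sum_jP_{0j}$. This means that $J$ is a $\mathfrak{gl}(V)$-submodule of $V^{\otimes N}$.

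But $V^{\otimes N}/J_0=\mathcal{A}_d$ is irreducible. Hence $J=J_0$, and the minimal value of $\dim A_d$ is $h_d$. $\square$

\subsection{The Koszul property}

We need Priddy's argument \cite{P} over a field that is not central.

\begin{lem}\label{L:priddy}
Let $B$ be an $\N$-graded ring generated by a field $B_0=\F$ and finitely many ordered letters of degree one, each commuting with $\F$ up to an automorphism of $\F$. Declare certain two-letter words bad. Suppose that each bad word is a combination of smaller words, and that the words with no bad subword form a left basis. Then $\Tor^B_r(\F,\F)$ is concentrated in degree $r$. It vanishes if no word of length $r$ has all its two-letter subwords bad.
\end{lem}
\textbf{Proof:} the $r$-th term $B_+\otimes_\F\cdots\otimes_\F B_+$ of the bar complex has a left basis of words cut into $r$ pieces, none containing a bad subword. Filter the complex by the underlying word. In the associated graded complex, the differential removes cuts at positions that are not bad. The summand attached to a word is therefore exact unless all its positions are bad. In that case the summand lies in homological degree equal to the length of the word. $\square$

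\begin{cor}\label{C:koszul}
The algebra $A$ is Koszul.
\end{cor}
\textbf{Proof:} Lemma \ref{L:priddy} applies to $\tA$, by Propositions \ref{P:str} and \ref{P:flat}. By Corollary \ref{C:free}, the bar complex of $\tA$ over $K$ is the tensor product of $K$ with the bar complex of $A$. $\square$

\section{The classical limit}

By Proposition \ref{P:flat}, the formula $\{f,f'\}=\lim_{\eta\to0}(ff'-f'f)/\eta$ defines a graded Poisson bracket on $\mathcal{A}$. We now compute the resulting bivector $\pi$ on $\Gr(k,n)$.

The cotangent space at a plane $M\subset V^*$ is $M\otimes M^\perp$. Identify $V^*$ with $H^1(E,\mathcal{L}^{-1})$. By \cite[\S2.2]{HP}, the Feigin--Odesskii bivector is, up to a constant,
\begin{equation}\label{E:FO}
(\phi\otimes s,\ \phi'\otimes s')\mapsto\langle\phi,\,MP(s,\phi',s')\rangle.
\end{equation}
Here $MP(s,\phi',s')=d^{-1}(s\phi')\,s'-d^{-1}(s'\phi')\,s$ is the triple Massey product, and $d$ is the \v{C}ech differential.

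\begin{prop}\label{P:poisson}
The bivector $\pi$ is the Feigin--Odesskii bivector of $\mathcal{L}$, up to a nonzero constant.
\end{prop}
\textbf{Proof:} write each element of $V^*$ as a combination of evaluations at $n$ fixed generic points, so that it acts on all entire functions. Put $\zeta=\theta'/\theta$, and for $s,s'\in V$ consider the entire function
$$\beta(s,s')=\zeta(x-y)\big(s(x)s'(y)-s'(x)s(y)\big).$$
It is symmetric in $x,y$ and skew-symmetric in $s,s'$. We claim that at $M$
\begin{equation}\label{E:pi}
\pi(\phi\otimes s,\phi'\otimes s')=-\langle\phi\otimes\phi',\beta(s,s')\rangle.
\end{equation}
Both sides are skew-symmetric forms on $M\otimes M^\perp$. It is therefore enough to treat the two cases $\phi=\phi'$ and $s=s'$.

Let $\phi_1,\ldots,\phi_k$ be any basis of $M$, put $\Phi=\phi_1\otimes\cdots\otimes\phi_k$, and choose $v_i\in V$ with $\langle\phi_i,v_j\rangle=\delta_{ij}$. Let $g\in\Lambda^{k-1}V$ be decomposable and let $v,v'\in V$. Put $f=g\wedge v$, $f'=g\wedge v'$ and $F=g\wedge v\wedge v'$, and assume that $\Phi(f)=\Phi(f')=0$. Translate $F$ by $\eta/n$ and $g$ by $\delta$, and apply $\rho_0$. We get a relation $r_\eta\in\Lambda^kV\otimes\Lambda^kV$ with $r_0=(-1)^{k-1}(f\otimes f'-f'\otimes f)$. Therefore
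$$\{f,f'\}(\Phi)=(-1)^k\langle\Phi\otimes\Phi,\ \partial_\eta r_\eta|_{\eta=0}\rangle.$$

The variation of $F$ and $g$ contributes nothing, since $\Phi\otimes\phi_j$ kills every skew-symmetric function. The shift of $Y$ by $\delta$ in the identification of $T_2$ contributes nothing, since $\Phi(f)=\Phi(f')=0$. What remains comes from $\gamma=1+\eta\zeta+O(\eta^2)$:
$$\{f,f'\}(\Phi)=\sum_{i,j=1}^k(-1)^{k+j-1}\Big\langle\bigotimes_{l\ne j}\phi_l,\ g\Big\rangle\ \big\langle\Phi\otimes\phi_j,\ \zeta(x_i-y)F(X,y)\big\rangle.$$

First take $g=v_1\wedge\cdots\wedge v_{k-1}$, $v=s$ and $v'=s'$. The differentials of $f,f'$ at $M$ are $\phi_k\otimes s$ and $\phi_k\otimes s'$. As $\phi_k$ kills all the factors of $F$, only the term $i=j=k$ survives. It gives (\ref{E:pi}) for $\phi=\phi'=\phi_k$.

Next, for $k\ge2$, take $g=v_1\wedge\cdots\wedge v_{k-2}\wedge s$, $v=v_{k-1}$ and $v'=v_k$. The differentials are $\pm\phi_k\otimes s$ and $\pm\phi_{k-1}\otimes s$. All pairings with $g$ vanish, so the bracket is $0$. This is (\ref{E:pi}) for $s=s'$, and the claim is proved.

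Finally, let $\phi'=\sum c_j\mathrm{ev}_{y_j}\in M$ and $s\in M^\perp$. Since $\sum c_js(y_j)=0$, the function $u_s(x)=\sum c_js(y_j)\zeta(x-y_j)$ is elliptic. Its polar parts form the cocycle $s\phi'$, so it represents $d^{-1}(s\phi')$ away from the points $y_j$. Applying $\phi'$ to $\beta(s,s')$ in the variable $y$ gives $s\,u_{s'}-s'u_s$. Thus (\ref{E:pi}) agrees with (\ref{E:FO}). $\square$

\section{Reduction to positive characteristic}

Proposition \ref{P:str} does not provide the sequence of normal elements that is used for quantum Grassmannians in \cite{LR}. Instead we reduce $\tA$ modulo a prime, so that the shifts acquire finite order. Reduction to finite fields was used for Sklyanin algebras in \cite{ATV1} and \cite{TV}.

\subsection{The ring $\bA$}

Call $I,J\in\PP$ \emph{adjacent} if $I\setminus J=\{i\}$ and $J\setminus I=\{j\}$. In that case $r_{\emptyset,I\cup J,I\cap J}$ has two terms. By (\ref{E:coef}) it reads
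\begin{equation}\label{E:adj}
p_Jp_I=\kappa_{IJ}\,p_Ip_J,\qquad\kappa_{IJ}=\pm\frac{\gamma(\l_I,\l_j)}{\gamma(\l_J,\l_i)}\cdot\frac{w_J\,\sigma_J(w_I)}{w_I\,\sigma_I(w_J)}.
\end{equation}
Put
$$g_I=\frac{w_I}{\prod_{a<b\in I}\theta(\l_a-\l_b)},\qquad g_{IJ}=\frac{\theta(\l_j-\l_i+\eta)\prod_{a\in I}\theta(\l_a-\l_j)}{w_J}.$$
The shift $\sigma_I$ adds $\eta$ to $\l_a-\l_j$ for $a\in I$. The shift $\sigma_J$ adds $\eta$ to $\l_a-\l_i$ for $a\in I\cap J$, and fixes the other differences within $I$. Hence
$$\kappa_{IJ}=\pm\frac{\sigma_J(g_I)}{g_I}\cdot\frac{\sigma_I(g_{IJ})}{g_{IJ}}.$$
Writing $H_I$ and $H_{IJ}$ for the divisors of $g_I$ and $g_{IJ}$ on $E^n$, we get
\begin{equation}\label{E:div}
\mathrm{div}\,\kappa_{IJ}=(\sigma_J-1)H_I+(\sigma_I-1)H_{IJ}.
\end{equation}

The curve $E$, the points $\eta,\delta\in E$, these divisors, and the finitely many coefficients $\varphi_S$ of Lemma \ref{L:garnir} are defined over a finitely generated subring of $\C$. After inverting one element of this subring, we may assume that in every fibre the curve is smooth, the $\varphi_S$ are nonzero rational functions, and (\ref{E:div}) holds. Map the subring to some $\overline{\F}_p$. By Chevalley's extension theorem, this map extends to a valuation ring $\mathfrak{o}\subset\C$ with residue field $\overline{\F}_p$.

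Let $\OO\subset K$ be the local ring of the model of $E^n$ over $\mathfrak{o}$ at the generic point of the special fibre $\bar E^n$. This is the ring of the Gauss valuation: it is a valuation ring, and every element of $K^\times$ is a complex number times a unit. It is stable under the $\sigma_I$, and the $\varphi_S$ are units in it. Its residue field is $\bK=\overline{\F}_p(\bar E^n)$. The $\sigma_I$ generate a \emph{finite} group $\Gamma$ of translations of $\bar E^n$.

Let $\tA_\OO\subset\tA$ be the $\OO$-span of all words, and let $\bA$ be its reduction modulo the maximal ideal of $\OO$. The straightening in Proposition \ref{P:str} only divides by units. So, for every order $\prec$, the standard words form a basis of $\tA_\OO$ over $\OO$ and of $\bA$ over $\bK$. The relations $r_{C,U,D}$ hold in $\bA$ with all their coefficients nonzero.

Given $I$, we can choose an order in which the elements of $I$ come first. Then $p_I$ times a standard word is standard. Hence \emph{left multiplication by $p_I$ is injective on $\bA$}.

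\subsection{Central elements}

\begin{prop}\label{P:center}
There are an integer $\ell>0$ and elements $\psi_I\in\bK^\times$ such that every $z_I=\psi_Ip_I^\ell$ is central in $\bA$. The ring $\bA$ is a finite module over its central subring $\bK^\Gamma[z_I:I\in\PP]$, and so is noetherian.
\end{prop}
\textbf{Proof:} fix $I$, let $\ell$ be a multiple of $|\Gamma|$, and put $H=\sum_{t=0}^{\ell-1}\sigma_I^tH_I$. This divisor is $\sigma_I$-invariant. If $J$ is adjacent to $I$, then (\ref{E:adj}) and (\ref{E:div}) give
$$p_Jp_I^\ell=\chi\,p_I^\ell p_J,\qquad\chi=\prod_{t=0}^{\ell-1}\sigma_I^t(\kappa_{IJ}),\qquad\mathrm{div}\,\chi=(\sigma_J-1)H.$$

The divisor $H'=\frac{\ell}{|\Gamma|}\sum_{\sigma\in\Gamma}\sigma H_I$ is $\Gamma$-invariant. The difference $H'-H$ is $\ell/|\Gamma|$ times a fixed divisor algebraically equivalent to zero. Over $\overline{\F}_p$ the group $\mathrm{Pic}^0$ is torsion, so for suitable $\ell$ there is $\psi$ with $\mathrm{div}\,\psi=H'-H$.

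Put $z=\psi p_I^\ell$. It commutes with $\bK$, and
$$p_Iz=\frac{\sigma_I(\psi)}{\psi}\,zp_I,\qquad p_Jz=\frac{\sigma_J(\psi)}{\psi}\,\chi\,zp_J.$$
Both factors have zero divisor, so they lie in $\overline{\F}_p^{\,\times}$ and are roots of unity. Replacing $z$ by a power, we may assume that it commutes with $p_I$ and with $p_J$ for all $J$ adjacent to $I$.

Now let $J\ne I$ be arbitrary and choose $j\in J\setminus I$. The relation $r_{\emptyset,I\cup j,J\setminus j}$ gives
\begin{equation}\label{E:exch}
p_Ip_J\in\sum_{i\in I\setminus J}\bK\,p_{(I\setminus i)\cup j}\;p_{(J\setminus j)\cup i}.
\end{equation}
By induction on $|J\setminus I|$, the element $z$ commutes with the right side. So $p_I(zp_J-p_Jz)=0$, whence $zp_J=p_Jz$. Thus $z$ is central. Taking powers again, we can use the same $\ell$ for all $I$.

Finally, $\bA$ is spanned over $\bK[z_I:I\in\PP]$ by the standard words in which each letter occurs fewer than $\ell$ times, and $\bK$ is finite over $\bK^\Gamma$. $\square$

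\subsection{Absence of zero divisors}

\begin{prop}\label{P:domain}
The ring $\bA$ is a domain.
\end{prop}
\textbf{Proof:} let $I=\{1,\ldots,k\}$. The element $z_I$ is central and regular, so $\bA$ embeds in $\bA[z_I^{-1}]$. The latter is a skew Laurent ring in $p_I$ over its part $B$ of length zero, and $B$ is noetherian. It suffices to prove that $B$ is a domain.

The weight spaces of $\bA$ have the same dimensions as those of $\mathcal{A}$. Hence those of $B$ have the same dimensions as those of the coordinate ring of the big cell, which is a polynomial ring in variables of weights $\e_j-\e_i$, $i\le k<j$. Grade $B$ by the sum of the last $n-k$ coordinates of the weight. Then $B_0=\bK$, and $B$ has Hilbert series $(1-t)^{-m}$.

Put $x_{ij}=p_I^{-1}p_{(I\setminus i)\cup j}$. By (\ref{E:adj}), conjugation by $p_I$ preserves $\bK x_{ij}$. By (\ref{E:exch}) and induction, $\bK$ and the $x_{ij}$ generate $B$. Order the $x_{ij}$ lexicographically by $(i,j)$.

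\smallskip\noindent
\textbf{Claim:} each decreasing two-letter word in the $x_{ij}$ is a combination of smaller words.

\smallskip\noindent
Up to a factor in $\bK^\times$, the product $x_{ij}x_{i'j'}$ is $p_I^{-2}\,p_{(I\setminus i)\cup j}\,p_{(I\setminus i')\cup j'}$, which is nonzero. If $i=i'$ or $j=j'$, its weight space has dimension one, and the claim follows. Let $i<i'$ and $j\ne j'$, so that the weight space has dimension two. Choose an order in which $I\setminus\{i,i'\}$ comes first, followed by $i'\prec j\prec j'\prec i$. For this order, $x_{ij}x_{i'j'}$ and $x_{ij'}x_{i'j}$ correspond to distinct standard words. So they form a basis of the weight space. Both are smaller than $x_{i'j'}x_{ij}$, which proves the claim.

\smallskip
The weakly increasing words thus span $B$, and they form a basis by the dimension count. By Lemma \ref{L:priddy}, $\Tor_r^B(\bK,\bK)=0$ for $r>m$. Hence every finitely generated graded left module $N$ has a finite free resolution. In particular, if $h_N$ is its Hilbert series,
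$$e(N)=\lim_{t\to1}(1-t)^mh_N(t)$$
is an integer.

For $J=(I\setminus i)\cup j$, the central element $z_Jz_I^{-1}$ lies in $\bK^\times x_{ij}^\ell$. The basis just found shows that these $m$ elements generate a polynomial ring $Z$ over $\bK$, and that $B$ is free over $Z$. A nonzero graded left ideal $N$ therefore contains a shifted copy of $Z$. So $e(N)>0$, and thus $e(N)\ge1$.

Let $y\in B$ be homogeneous and nonzero, with left annihilator $N$. Then $e(N)+e(By)=e(B)=1$, which forces $N=0$. $\square$

\paragraph{}The use of an integral multiplicity in the last step goes back to \cite{ATV2}.

\subsection{Duality}

\begin{prop}\label{P:gor}
For every finitely generated graded left $\bA$-module $N$, we have $\Ext^i(N,\bA)=0$ for $i>m+1$. Moreover $\Ext^i(\bK,\bA)$ vanishes for $i\ne m+1$, and has dimension one over $\bK$ for $i=m+1$.
\end{prop}
\textbf{Proof:} let $\mathcal{Z}$ be the polynomial ring over $\bK$ in variables $Z_I$, $I\in\PP$, acting on $\bA$ through the $z_I$. We first show that $\bA$ is a Cohen--Macaulay $\mathcal{Z}$-module. Its dimension is $m+1$, by the Hilbert series.

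For $\alpha\in\N^\PP$, let $p^\alpha$ be the weakly increasing word with multiplicities $\alpha$. It is standard exactly when the support of $\alpha$ is a chain. For words of equal length, $p^\alpha<p^{\alpha'}$ means that the first nonzero entry of $\alpha-\alpha'$ is positive, so this order is compatible with addition of exponents.

Since $z_I$ is central, $z_Ip^\alpha$ is a nonzero multiple of $p^{\alpha'}$, where $\alpha'$ is obtained by adding $\ell$ to $\alpha_I$. If $p^{\alpha'}$ is not standard, it is a combination of smaller standard words. Filter $\bA$ by exponents. The associated graded $\mathcal{Z}$-module is then a direct sum of cyclic modules, generated by the standard $p^\alpha$ with all $\alpha_I<\ell$. The summand generated by $p^\alpha$ is the face ring of the star of the support of $\alpha$ in the order complex of $\PP$.

The order complex of a distributive lattice is shellable \cite{Bj}, so it and all its stars are Cohen--Macaulay \cite[Ch.~5]{BH}. These face rings thus have depth $m+1$, and their Koszul homology with respect to the $Z_I$ vanishes above degree $|\PP|-m-1$. Filtering the Koszul complex of $\bA$ by total exponent gives the same vanishing for $\bA$. So $\bA$ has depth $m+1$, as required.

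Let $Q$ be a graded Noether normalization of $\bK^\Gamma[z_I:I\in\PP]$. It is a central polynomial ring in $m+1$ variables, and $\bA$ is free of finite rank over it. Consider the left $\bA$-module $\omega=\mathrm{Hom}_Q(\bA,Q)$. Since $h(t^{-1})=(-1)^{m+1}t^nh(t)$, the Hilbert series of $\omega$ equals that of $\bA$ up to a power of $t$.

By Proposition \ref{P:domain}, every nonzero left ideal of $\bA$ contains a nonzero element of $Q$. So every nonzero element of $\omega$ has zero annihilator. A nonzero element of lowest degree then generates a free submodule with the same Hilbert series as $\omega$. Hence $\omega\simeq\bA$ up to a shift. Both assertions now follow from $\Ext^i_{\bA}(N,\omega)=\Ext^i_Q(N,Q)$. $\square$

\paragraph{}The last two paragraphs of the proof follow Stanley's Gorenstein criterion \cite{St}; see \cite{JZ} for other noncommutative versions.

\section{Structure of the algebra $A_{k,n}(\eta)$}

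It remains to lift the results of Section 5 to $\tA$ and to descend them to $A$. Recall that a connected graded noetherian algebra $A$ is \emph{Artin--Schelter Gorenstein of dimension $r$} if, on each side, it has graded injective dimension $r$, and $\Ext^i_A(\C,A)$ is zero for $i\ne r$ and one-dimensional for $i=r$.

\begin{theo}
Let $E$ be any complex elliptic curve and $1\le k\le n-1$. The algebras $A_{k,n}(\eta)$, $\eta\in\C$, form a flat deformation of the Pl\"ucker algebra which quantizes the Feigin--Odesskii Poisson structure of $\mathcal{L}$ on $\Gr(k,n)$. For every $\eta\in\C$, the algebra $A_{k,n}(\eta)$
\begin{enumerate}
\item has the Hilbert series of the Pl\"ucker algebra and is Koszul;
\item is a left and right noetherian domain;
\item is Artin--Schelter Gorenstein of dimension $k(n-k)+1$.
\end{enumerate}
\end{theo}
\textbf{Proof:} the first sentence and (1) are Propositions \ref{P:flat} and \ref{P:poisson} and Corollary \ref{C:koszul}. By Lemma \ref{L:op}, it suffices to prove (2) and (3) on the left.

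After multiplication by complex numbers, any two nonzero elements of $\tA$ lie in $\tA_\OO$ and have nonzero images in $\bA$. Their product is nonzero by Proposition \ref{P:domain}. So $\tA$ is a domain, and so is its subring $A$.

Let $N$ be a graded left ideal of $A$. By Corollary \ref{C:free}, $\tilde N=K\iota(N)=\tA\,\iota(N)$ is a graded left ideal of $\tA$ with $\dim_K\tilde N_d=\dim N_d$. Since $\OO$ is a valuation ring, $\tilde N\cap\tA_\OO$ is a direct summand of $\tA_\OO$ in each degree. Its image $\bar N$ is thus a graded left ideal of $\bA$ with $\dim_{\bK}\bar N_d=\dim N_d$. Consequently $N\mapsto\bar N$ preserves strict inclusions. By Proposition \ref{P:center}, the graded left ideals of $A$ satisfy the ascending chain condition. As $A$ is $\N$-graded, it is left noetherian. This proves (2).

Keep this notation. The module $\tA_\OO/(\tilde N\cap\tA_\OO)$ is free of finite rank over $\OO$ in each degree, and its reduction is $\bA/\bar N$. Take a resolution of $\bA/\bar N$ by graded free modules of finite rank. By Nakayama's lemma in each degree, it lifts step by step to a free resolution $F_\bullet$ over $\tA_\OO$.

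In each internal degree, $\mathrm{Hom}(F_\bullet,\tA_\OO)$ is a complex of finite free right $\OO$-modules. Such a complex is the direct sum of a contractible complex and one whose differential vanishes modulo the maximal ideal. Proposition \ref{P:gor} therefore gives $\Ext^i(\tA/\tilde N,\tA)=0$ for $i>m+1$. For $N=A_{>0}$, it also shows that $\Ext^i(K,\tA)$ vanishes for $i\ne m+1$ and is one-dimensional for $i=m+1$.

Finally, by Corollary \ref{C:free}, $\tA$ is free over $A$ on both sides. Since $A$ is noetherian,
$$\Ext^i_{\tA}(\tA/\tilde N,\tA)=\Ext^i_A(A/N,\tA)=\Ext^i_A(A/N,A)\otimes_\C K.$$
This proves (3). $\square$

\paragraph{}Every line bundle of degree $n$ on $E$ is a translate of $\mathcal{L}$, so the theorem covers all of them. Feigin--Odesskii structures on Grassmannians are also attached to stable bundles of higher rank \cite{HP}; these are not treated here.

{\small
\begin{thebibliography}{99}
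\bibitem{ATV1} M. Artin, J. Tate, M. Van den Bergh, \emph{Some algebras associated to automorphisms of elliptic curves}, The Grothendieck Festschrift I, Birkh\"auser (1990).
\bibitem{ATV2} M. Artin, J. Tate, M. Van den Bergh, \emph{Modules over regular algebras of dimension 3}, Invent. Math. 106 (1991).
\bibitem{Bj} A. Bj\"orner, \emph{Shellable and Cohen--Macaulay partially ordered sets}, Trans. Amer. Math. Soc. 260 (1980).
\bibitem{BH} W. Bruns, J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press (1993).
\bibitem{Ch} I. Cherednik, \emph{Special bases of irreducible representations of a degenerate affine Hecke algebra}, Funct. Anal. Appl. 20 (1986).
\bibitem{CKS} A. Chirvasitu, R. Kanda, S. P. Smith, \emph{Elliptic R-matrices and Feigin and Odesskii's elliptic algebras}, arXiv:2006.12283.
\bibitem{ES} P. Etingof, O. Schiffmann, \emph{A link between two elliptic quantum groups}, Asian J. Math. 2 (1998).
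\bibitem{FP} G. Felder, V. Pasquier, \emph{A simple construction of elliptic R-matrices}, Lett. Math. Phys. 32 (1994).
\bibitem{Fu} W. Fulton, \emph{Young tableaux}, Cambridge University Press (1997).
\bibitem{Ho} M. Hochster, \emph{Grassmannians and their Schubert subvarieties are arithmetically Cohen--Macaulay}, J. Algebra 25 (1973).
\bibitem{HP} Z. Hua, A. Polishchuk, \emph{Feigin--Odesskii brackets associated with Kodaira cycles and positroid varieties}, arXiv:2404.03935.
\bibitem{JZ} P. J\o rgensen, J. J. Zhang, \emph{Gourmet's guide to Gorensteinness}, Adv. Math. 151 (2000).
\bibitem{KMR} A. Kleshchev, A. Mathas, A. Ram, \emph{Universal graded Specht modules for cyclotomic Hecke algebras}, Proc. London Math. Soc. 105 (2012).
\bibitem{LR} T. H. Lenagan, L. Rigal, \emph{Quantum graded algebras with a straightening law and the AS-Cohen--Macaulay property for quantum determinantal rings and quantum grassmannians}, J. Algebra 301 (2006).
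\bibitem{O} A. Odesskii, \emph{Elliptic algebras}, Russian Math. Surveys 57 (2002), arXiv:math/0303021.
\bibitem{OF} A. Odesskii, B. Feigin, \emph{Quantized moduli spaces of the bundles on the elliptic curve and their applications}, arXiv:math/9812059.
\bibitem{P} S. Priddy, \emph{Koszul resolutions}, Trans. Amer. Math. Soc. 152 (1970).
\bibitem{SU} Y. Shibukawa, K. Ueno, \emph{Completely $\Z$ symmetric R matrix}, Lett. Math. Phys. 25 (1992).
\bibitem{St} R. Stanley, \emph{Hilbert functions of graded algebras}, Adv. Math. 28 (1978).
\bibitem{TV} J. Tate, M. Van den Bergh, \emph{Homological properties of Sklyanin algebras}, Invent. Math. 124 (1996).
\end{thebibliography}
}
\end{document}
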